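# Sharp $L^q$ bounds for spectral clusters on manifolds with boundary in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smith and Sogge proved the sharp $L^2\to L^q$ bounds for spectral clusters on compact surfaces with boundary. They conjectured the analogue in dimension $n\ge3$, with critical exponent $(6n+4)/(3n-4)$. We prove this conjecture for every smooth compact manifold with boundary, with Dirichlet or Neumann conditions. The result holds for all $q$, including the critical exponent, with no loss.

## 1. Introduction

Let $M$ be a smooth compact $n$-manifold with boundary. Let $\mathcal L=\rho^{-1}\sum\partial_i(\rho g^{ij}\partial_j)$, with a smooth metric and density, and impose Dirichlet or Neumann conditions. Let $\Pi_\lambda$ be the spectral projection of $\sqrt{-\mathcal L}$ onto $[\lambda,\lambda+1]$. Put
$$q_*=\frac{6n+4}{3n-4},\qquad 
\gamma(q)=\begin{cases}\left(\frac23+\frac{n-2}2\right)\left(\frac12-\frac1q\right),&2\le q\le q_*,\\[2pt] n\left(\frac12-\frac1q\right)-\frac12,&q_*\le q\le\infty.\end{cases}$$

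**Theorem 1.** *Let $n\ge3$. For all $2\le q\le\infty$ and $\lambda\ge1$,*
$$\|\Pi_\lambda f\|_{L^q(M)}\le C\lambda^{\gamma(q)}\|f\|_{L^2(M)}.\tag{1.1}$$
*Consequently $\|\cos(t\sqrt{-\mathcal L})f\|_{L^q_xL^2_t(M\times[-1,1])}\le C\|f\|_{H^{\gamma(q)}}$.*

The second statement follows from the first by Plancherel's theorem in $t$ and Minkowski's inequality. The exponent is optimal on every $M$ for $q\ge q_*$. For $q\le q_*$ it is attained by the whispering gallery modes of the ball, which concentrate on a set of volume $\lambda^{-2/3-(n-2)/2}$ (see [Gr, SS2]).

**Previous results.** Sogge [So] proved the sharp bounds on closed manifolds. The same bounds hold for strictly concave boundaries [Gr, SS1, Ar].

For general boundaries, Smith and Sogge [SS2] proved (1.1) for all $q$ when $n=2$, for $q\ge5$ when $n=3$, and for $q\ge4$ when $n\ge4$. They conjectured Theorem 1. To my knowledge their ranges have not been enlarged.

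Results for Lipschitz metrics apply after doubling $M$. They give the larger exponent $\frac{2(n-1)}3(\frac12-\frac1q)$ for $q\le\frac{2(n+1)}{n-1}$ [Sm], and they give (1.1) for $q>\frac{6n-2}{n-1}$ [KST]. Sharp dispersive estimates in strictly convex domains are proved in [ILLP].

**What is new.** Theorem 1 is new for $2<q<5$ when $n=3$, and for $2<q<4$ when $n\ge4$. These ranges contain the whole whispering gallery range and the endpoint $q_*$.

**Method.** By interpolation with $q=2$ and the known case $q=\infty$ [SS2], it suffices to treat $q=q_*$.

Section 3 reduces an arbitrary boundary, without loss, to a strictly convex one by induction on scales. Tangential decoupling costs an arbitrarily small power of the scale, while parabolic rescaling gains a fixed power.

Section 4 conjugates the convex problem to the Friedlander model, in the spirit of Melrose [Me1, Me2].

Section 5 treats the high gallery modes. It uses the slabs of [SS2] and combines refined decoupling on each slab with tangential dispersion between slabs. Barron [Ba] combined decoupling and dispersion in a similar way on cylinders.

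Section 6 treats the low modes by a Kakeya–Nikodym argument of the type in [BS, GWX].

## 2. Preliminaries

From now on $q=q_*$ and $d=n-2$. We put $s=\frac12-\frac1q=\frac3{3n+2}$ and $\delta=\gamma(q)$, so that
$$\delta=ns-\tfrac12=\tfrac{ds}2+\tfrac{2s}3,\qquad (n+1)s-1=\tfrac1q-\tfrac{ds}2=\tfrac s3.\tag{2.1}$$
With $q_m=2(m+2)/m$ we have $q_{d+1}<q<q_d\le6$.

We write $\|\cdot\|$ for the $L^2$ norm and $D=-ih\partial$, and we use the standard semiclassical calculus [Zw]. Error terms in phases are understood in $C^\infty$ on compact sets. We fix an even bump function $0\le\phi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

### 2.1. Boundary problems

Coordinates are $z=(x,z')$ with $x\ge0$ and $z'=(t,y)\in\mathbb R\times\mathbb R^d$. The dual variables are $\zeta=(\xi,\zeta')$ with $\zeta'=(\tau,\eta)$. A smooth function is *admissible* if it satisfies the chosen condition, $u=0$ or $\partial_xu=0$, at $x=0$.

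We consider symbols $p=\xi^2+r(z,\zeta')$, where $r$ is a real polynomial of degree at most two in $\zeta'$ with smooth coefficients. Let $P=D_x^2+R$ be the corresponding operator in symmetric divergence form. This quantization is covariant under conjugation by $e^{i\Theta(z')/h}$ and under changes of $z'$ with constant Jacobian. We write $|\cdot|_N$ for the $C^N$ norm of the coefficients on $|z|\le4$, and
$$[u]=\|u\|+h^{-1}\|Pu\|.$$

A *cutoff* is a function $\chi(z,\zeta')\in C_c^\infty$ that is independent of $x$ near $x=0$. The tangential operator $\mathrm{Op}(\chi)=\chi(z,D')$ preserves admissibility and is bounded on $L^q$. Since $D_x^2u=Pu-Ru$, compactly supported admissible functions satisfy
$$\|\mathrm{Op}(\chi)u\|_{H^2_h}+[\mathrm{Op}(\chi)u]\lesssim[u].$$
For admissible $v$, Sobolev's inequality and Green's formula give
$$\|v\|_q\lesssim h^{-\delta-1/2}\|v\|_{H^1_h},\qquad \|D_xv\|^2+\langle Rv,v\rangle=\langle Pv,v\rangle.\tag{2.2}$$
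In particular, the $O(h)$ remainders of the tangential calculus contribute $O(h^{1/2-\delta})[u]$ in $L^q$.

**Lemma 2.** *Suppose that $x+|r|\ge c>0$ on the support of a cutoff $\chi$. Suppose also that, near this support, the fibres of $\{p=0\}$ satisfy $\partial_\zeta p\neq0$ and have definite second fundamental form. Then $\|\mathrm{Op}(\chi)u\|_q\lesssim h^{-\delta}[u]$. The number of derivatives of $p$ that enter the constant depends only on $n$.*

*Proof.* Normalize $[u]=1$ and put $v=\mathrm{Op}(\chi)u$. We use the following theorem of [KTZ]: a normalized, compactly microlocalized $O(h)$ quasimode on $\mathbb R^n$, for a real symbol satisfying this curvature condition, is $O(h^{-\delta})$ in $L^q$. A partition of unity leaves three cases.

If $x>0$ on the support of $\chi$, that theorem applies, since large $\xi$ is elliptic.

If $r>0$ on the support, then (2.2) and Gårding's inequality give $\|v\|_{H^1_h}\lesssim h^{1/2}$, which suffices.

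If $r<0$ on the support, let $\Lambda$ be an elliptic tangential operator with real symbol equal to $\sqrt{-r}$ there. Then $v_\pm=(D_x\pm\Lambda)v$ satisfies $(D_x\mp\Lambda)v_\pm=O(h)$. By the energy estimate its trace at $x=0$ is $O(1)$ in $L^2$. Continue it to small $x<0$ by the homogeneous equation and apply [KTZ]. Finally, $2\Lambda v=v_+-v_-$. ∎

### 2.2. Oscillatory integrals

We use the decoupling theorem [BD]. Suppose that each $F_Q$ on $\mathbb R^{1+m}$ has Fourier support within $O(K^{-2})$ of a uniformly elliptic smooth graph, over boundedly overlapping cubes $Q$ of side $\approx K^{-1}$. Then
$$\Big\|\sum F_Q\Big\|_{\bar q}\le C_\epsilon K^\epsilon\Big(\sum\|F_Q\|_{\bar q}^2\Big)^{1/2},\qquad 2\le\bar q\le q_m.\tag{2.3}$$

In this subsection $z=(t,X)$, with $X,\omega\in\mathbb R^m$, and $h^{1/2}\le\theta\le1$. Consider
$$\mathcal Eg(z)=h^{-m/2}\int e^{i\varphi(z,\omega)/h}b(z,\omega)g(\omega)\,d\omega.\tag{2.4}$$
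We assume:

- $\varphi$ and $b$ are bounded in $C^\infty$ on a fixed bounded convex set containing the support of $b$;
- $\partial_X\partial_\omega\varphi-I$, $\partial_X\partial_\omega^2\varphi$ and $\partial_t\partial_\omega^2\varphi+2I$ are small;
- $\partial_\omega^k\varphi=O(\theta)$ for $k\ge2$ and $|t|\le2\theta$.

The theorems of Hörmander and Stein (see [St]) give
$$\|\mathcal Eg(t,\cdot)\|\lesssim\|g\|,\qquad\|\mathcal Eg\|_{q_m}\lesssim h^{-1/q_m}\|g\|.\tag{2.5}$$

Put $\ell=(h\theta)^{1/2}$ and $\Delta=h/\ell$. The *$\theta$-packets* are the elements of a tensor product Parseval frame
$$\gamma_\nu(\omega)=\Delta^{-m/2}e^{-iv_\nu\cdot\omega/h}\gamma_0\big((\omega-\omega_\nu)/\Delta\big),\qquad(\omega_\nu,v_\nu)\in\Delta\mathbb Z^m\times\ell\mathbb Z^m,$$
with $\gamma_0\in C_c^\infty$. For $|t|\le2\theta$ and any fixed $M_0>m+1$, integration by parts gives
$$|\mathcal E\gamma_\nu|\lesssim\ell^{-m/2}w_\nu,\qquad w_\nu(z)=\big(1+\ell^{-1}|\partial_\omega\varphi(z,\omega_\nu)-v_\nu|\big)^{-M_0}.\tag{2.6}$$
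Packets with large $v_\nu$ contribute $O(h^\infty)$, so we keep $(\omega_\nu,v_\nu)$ bounded.

The next lemma is a weighted form of refined decoupling, which is due to [GIOW] and, for variable coefficients, to [ILX]. We include a proof, using the iteration of [BHS].

**Lemma 3.** *Let $u=\sum a_\nu\mathcal E\gamma_\nu$ and $\mathfrak m=\sum|a_\nu|^2w_\nu$. For every $\epsilon>0$,*
$$\int_{|t|\le\theta}|u|^{q_m}\mathfrak m^{1-q_m/2}\,dz\lesssim h^{-1-\epsilon}\sum|a_\nu|^2.$$

*Proof.* Write $\bar q=q_m$ and let $K\approx h^{-\epsilon}$ be dyadic. For a cube $Q$, define $u_Q$ and $\mathfrak m_Q$ by restricting the sums to $\omega_\nu\in Q$.

Let $Q$ have centre $\omega_Q$ and side $\alpha$, where $K^3\Delta\le\alpha\le K^{-3}$. Use the coordinates $(t,V)$, where $V=\partial_\omega\varphi(z,\omega_Q)$. Then
$$\varphi(z,\omega_Q+\alpha\omega')=\varphi(z,\omega_Q)+\alpha V\cdot\omega'+\alpha^2H(t,V,\omega'),$$
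and $\partial_t\partial_{\omega'}^2H$ is close to $-2I$.

Cover the slab by cells of length $K^3h/\alpha^2$ in $t$ and width $K^3h/\alpha\le\ell$ in $V$. For $\omega_\nu\in Q$, the weight $w_\nu$ is comparable to a constant on each doubled cell.

Fix a cell with centre $(t_1,V_1)$, and rescale $t$ by $h/\alpha^2$ and $V$ by $h/\alpha$. The cell now has size $K^3$. On it, $h^{-1}(\varphi(z,\omega)-\varphi(z,\omega_Q))$ is an affine function with gradient $(\partial_tH(t_1,V_1,\omega'),\omega')$, plus a function that is bounded and smooth at the scale of the cell.

Let $Q'$ range over the subcubes of $Q$ of side $\alpha/K$. Multiply $u_{Q'}$ by $e^{-i\varphi(z,\omega_Q)/h}$ and by a bump function adapted to the cell. Up to $O(K^{-\infty})=O(h^\infty)$, the results satisfy the hypothesis of (2.3).

For positive numbers $A_{Q'}$ and $m_{Q'}$, Hölder's inequality gives
$$\Big(\sum A_{Q'}^2\Big)^{\bar q/2}\Big(\sum m_{Q'}\Big)^{1-\bar q/2}\le\sum A_{Q'}^{\bar q}\,m_{Q'}^{1-\bar q/2}.$$
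Apply (2.3) and this inequality on each cell, and sum over the cells:
$$\int|u_Q|^{\bar q}\mathfrak m_Q^{1-\bar q/2}\le C_\epsilon K^\epsilon\sum_{Q'}\int|u_{Q'}|^{\bar q}\mathfrak m_{Q'}^{1-\bar q/2}+O(h^\infty)\sum_{\omega_\nu\in Q}|a_\nu|^2.$$
For the error we used $\mathfrak m_Q\ge h^C\sum_{\omega_\nu\in Q}|a_\nu|^2$. The slab on the right is longer by $O(K^{-3}\theta)$.

We reach side $K^{-3}$ by the triangle inequality, at a cost $K^C$. We then iterate at most $1/\epsilon$ times, until the side is at most $K^4\Delta$. At that scale (2.6) gives $|u_Q|^2\lesssim K^C\ell^{-m}\mathfrak m_Q$. Finally, $\int w_\nu\lesssim\theta\ell^m$ and $\theta\ell^{m-m\bar q/2}=h^{-1}$. The total loss is $h^{-C\epsilon}$. ∎

## 3. Reduction to a strictly convex boundary

Put
$$p_\kappa=\xi^2+\tau+|\eta|^2+\kappa(t)x.$$
The symbol $p_1$ is the Friedlander model. Sections 4–6 prove the following.

**Proposition 4.** *There are $N_0$, $\varepsilon_0>0$, $C$ and a cutoff $\chi$, equal to $1$ near $(z,\zeta')=0$, with this property. If $|p-p_1|_{N_0}\le\varepsilon_0$, $0<h\le1$, and $u$ is admissible and supported in $|z|\le1$, then*
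$$\|\mathrm{Op}(\chi)u\|_q\le Ch^{-\delta}[u].\tag{3.1}$$

Let $J=12/s=4(3n+2)$ and fix a large $N\ge N_0$. Let $\mathcal P_\varepsilon$ be the set of symbols $p_\kappa+w$ such that $\kappa$ is a real polynomial of degree less than $3J$, $\sup_{|t|\le4}|\kappa|\le1$, and $|w|_N\le\varepsilon$.

Given $h_1>0$, let $A$ be the least constant such that
$$\|\phi(|D'|)u\|_q\le Ah^{-\delta}[u]$$
for all $p\in\mathcal P_\varepsilon$, all $h\in[h_1,1]$, and all admissible $u$ supported in $|z|\le1$. It is finite by (2.2).

**Proposition 5.** *For some $\varepsilon>0$, the constant $A$ is bounded independently of $h_1$.*

*Proof of Theorem 1 from Proposition 5.* Let $h=1/\lambda$ and $u=\Pi_\lambda f$, with $\|f\|=1$. In boundary normal coordinates, a localization of $u$ satisfies $[u]\lesssim1$ for $p=\xi^2+|\zeta'|^2_{g(z)}-1$. Lemma 2 handles everything away from the glancing set $\{x=r=0\}$. Its elliptic argument also covers large $\zeta'$.

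At a glancing point, arrange that $z=0$, $g(0)=I$ and $\zeta'=(1,0)$. Conjugate by $e^{it/h}$ and set
$$t=2Tt^*,\qquad(x,y)=\alpha T(x^*,y^*),\qquad h^*=h/(\alpha^2T),\qquad T=\alpha^3.$$
Then $\alpha^{-2}p$ becomes $p_0+O(\alpha)$, which lies in $\mathcal P_\varepsilon$ for a fixed small $\alpha$. Proposition 5 bounds $u$ microlocally near the glancing point, and the glancing set is compact. ∎

### 3.1. Rescaling

**Lemma 6.** *Let $p\in\mathcal P_\varepsilon$, $|(t_0,y_0)|\le3$ and $|\eta_0|\le3$. Let $\alpha$ be small and $0<T\le\alpha^{1/J}$. There is a substitution $u(z)=e^{i\Theta(z')/h}u^*(z^*)$, preserving admissibility and with constant Jacobian $\approx(\alpha T)^{n-1}T$, that turns $\alpha^{-2}P$ into the operator with parameter $h^*=h/(\alpha^2T)$ and symbol $p_{\kappa^*}+w^*$. Here $\deg\kappa^*<3J$ and*
$$\kappa^*(t^*)=\frac T\alpha\big(\kappa(t_0+Tt^*)+O(\varepsilon)\big),\qquad|w^*|_N\le\varepsilon.$$
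*For fixed $\alpha$ and $T$, the induced map of phase space is $O(\varepsilon)$-close to*
$$t=t_0+Tt^*,\quad x=\alpha Tx^*,\quad y=y_0+2\eta_0(t-t_0)+\alpha Ty^*,$$
$$\eta=\eta_0+\alpha\eta^*,\qquad\tau+|\eta|^2=\alpha^2(\tau^*+|\eta^*|^2).$$

*Proof.* On $x=0$, solve $r=0$ as $\tau=-H(t,y,\eta)$, where $H=|\eta|^2+O(\varepsilon)$. Follow the Hamilton flow of $H$ through $(t_0,y_0,\eta_0)$. Let $\bar y,\bar\eta,\bar\tau$ be the Taylor polynomials at $t_0$, of degree $3J$, of $y,\eta,\tau$ along this curve. Using polynomials avoids a loss of derivatives.

Put $\tilde y=y-\bar y(t)$ and $\Theta=\bar\eta\cdot\tilde y+\int_{t_0}^t(\bar\tau+\bar\eta\cdot\bar y')$. The new dual variables are given by
$$\eta=\bar\eta+\tilde\eta,\qquad\tau=\bar\tau+\bar\eta'\cdot\tilde y+\tilde\tau-\bar y'\cdot\tilde\eta.$$
The new symbol is $p_\kappa+\tilde w$, and the coefficients of $\tilde w$ are $O(\varepsilon)$ in $C^N$. By Hamilton's equations, the restrictions of $\tilde w$, $\partial_{\tilde y}\tilde w$ and $\partial_{\tilde\eta}\tilde w$ to the $t$-axis are $O(|t-t_0|^{3J})$.

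Scale $t-t_0$ by $T$, $(x,\tilde y)$ by $\alpha T$, $(\xi,\tilde\eta)$ by $\alpha$, and $\tilde\tau$ by $\alpha^2$. Then divide by $\alpha^2$. Expand the coefficients of $\tilde w$ in Taylor polynomials of degree less than $3J$. The remainders contribute $O(\varepsilon\alpha^{-2}T^{3J})=O(\varepsilon\alpha)$ in $C^N$.

The monomials $(t-t_0)^k$, $(t-t_0)^k\tilde y_i$ and $(t-t_0)^k\tilde\eta_i$ do not occur. The monomials $(t-t_0)^kx$ are put into $\kappa^*$. The monomials $\tilde\tau$ and $\tilde\eta_i\tilde\eta_j$ are removed by linear changes of $t^*$ and $y^*$ that are $O(\varepsilon)$-close to the identity. Every other monomial acquires a factor $O(\alpha+T)$. Hence $|w^*|_N\le C\varepsilon(\alpha+T)\le\varepsilon$. ∎

### 3.2. One slab

Fix $p\in\mathcal P_\varepsilon$ and $u$ with $[u]=1$. Let $v$ be $\phi(|D'|)u$ multiplied by a bump function of $z'$ that is supported in $|z'|\le2$ and equals $1$ near the unit ball. This factor changes the function by $O(h^\infty)$, and $[v]\le C$.

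In the rest of this section, $C$ is independent of $\varepsilon$ and of the small scales $\alpha,T,\rho$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $(\varepsilon,h)\to0$ with these scales bounded below, uniformly in $p$ and $u$. The scales will be chosen first and $\varepsilon$ last.

Let $c_0$ be a small dimensional constant and $\phi_0=\phi(\cdot/c_0)$. For $S=(t_0,\alpha,T)$ put
$$\chi_S=\phi_0\Big(\frac x{\alpha T}\Big)\phi_0\Big(\frac{t-t_0}T\Big)\phi_0\Big(\frac{\tau+|\eta|^2}{\alpha^2}\Big).$$
Define $\tilde\chi_S$ in the same way with $\phi$ in place of $\phi_0$. Since $v$ is compactly localized in $(z,\zeta')$, these symbols act on it as cutoffs.

**Lemma 7.** *Suppose $T\le\alpha^{1/J}$ and $T|\kappa(t)|\le\alpha/2$ for $|t-t_0|\le4T$. Then*
$$h^\delta\|\mathrm{Op}(\chi_S)v\|_q\le CA\alpha^{s/4}\big(T^{-1/2}\|\mathrm{Op}(\tilde\chi_S)v\|+T^{1/2}\big)+o(1)(1+A).$$

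*Proof.* Partition $\eta$ smoothly into cubes of side $c_0\alpha$, with centres $\eta_i$. For each $i$, partition $y-2\eta_i(t-t_0)$ smoothly into cubes of side $c_0\alpha T$. This gives $\chi_S=\sum\chi_{il}$. Put $v_{il}=\mathrm{Op}(\chi_{il})v$.

Since $q<q_d$, we may apply (2.3) in $z'$ for each fixed $x$. Minkowski's inequality and the bounded spatial overlap in $l$ then give
$$\|\mathrm{Op}(\chi_S)v\|_q\le C\alpha^{-s/12}\Big(\sum\|v_{il}\|_q^2\Big)^{1/2}+o(1)h^{-\delta}.$$

Rescale $v_{il}$ by Lemma 6. The new symbol lies in $\mathcal P_\varepsilon$. The new function is supported in $|z^*|<1$ and microlocalized in $|\zeta'^*|<1$. By (2.1),
$$\big((\alpha T)^{n-1}T\big)^{-s}(\alpha^2T)^\delta=\alpha^{s/3}T^{-1/2}.$$
So the definition of $A$ gives
$$h^\delta\|v_{il}\|_q\le CA\alpha^{s/3}\big(T^{-1/2}\|v_{il}\|+T^{1/2}h^{-1}\|Pv_{il}\|\big)+o(1).$$

It remains to square-sum the right side. We have
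$$\tfrac ih[P,\mathrm{Op}(\chi_{il})]=\mathrm{Op}(\{r,\chi_{il}\})+2D_x\mathrm{Op}(\partial_x\chi_{il})+O(h).$$
Markov's inequality gives $|\kappa'|\le C\alpha/T^2$ on the slab. Hence $|\{r,\chi_{il}\}|\le C/T+o(1)$.

Also $|\partial_x\chi_{il}|\le C/(\alpha T)$, and $|r|\le C\alpha^2$ on the support of $\chi_S$. Thus Green's formula (2.2) gives
$$\|D_x\mathrm{Op}(\partial_x\chi_{il})v\|\le C\alpha\|\mathrm{Op}(\partial_x\chi_{il})v\|+o(1).$$
The symbols $\chi_{il}$ have bounded overlap, so Gårding's inequality yields
$$\sum\big(T^{-1}\|v_{il}\|^2+Th^{-2}\|Pv_{il}\|^2\big)\le CT^{-1}\|\mathrm{Op}(\tilde\chi_S)v\|^2+CT+o(1).\qquad∎$$

### 3.3. Mass estimates

Part (b) below is a localized energy estimate for concave boundaries; compare [Bl].

**Lemma 8.** (a) *We have $\|\mathrm{Op}(\tilde\chi_S)v\|^2\le CT+o(1)$.*

(b) *Let $v_-=\chi_-(t)v$, where $\kappa\le-\rho/2$ on the support of $\chi_-$ and the derivatives of $\chi_-$ are bounded in terms of $\rho$. Let $\Gamma=\phi(x/\alpha^2)\phi((\tau+|\eta|^2)/\alpha^2)$. Then*
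$$\|\mathrm{Op}(\Gamma)v_-\|^2\le C_\rho\alpha+o(1).$$

*Proof.* (a) Let $g(t)$ be a bounded primitive of $T^{-1}\phi((t-t_0)/T)^2$. Then
$$\langle g'v,v\rangle=\langle\tfrac ih[P,g]v,v\rangle+o(1)\le C+o(1).$$

(b) First let $e$ be a cutoff with $|e|\le C$, supported where $\alpha^2\le x\le2\alpha^2$ and $|\tau+|\eta|^2|\le2\alpha^2$. Take
$$a=b(x)\arctan(\xi/\alpha),$$
where $b$ is nondecreasing, vanishes near $x=0$, and equals $1$ for $x\ge\alpha^2$. Cut $a$ off for large $\xi$, where $p$ is elliptic.

In the interior, $v_-$ is microlocalized to $|p|\le\alpha^2$ up to $O(h)$. On the part of this set that carries $v_-$,
$$\{p,a\}=2b'\xi\arctan(\xi/\alpha)-\frac{\alpha\,b\,\partial_xr}{\alpha^2+\xi^2}\ge c\rho\alpha^{-1}|e|^2.$$
Since $|\langle\frac ih[P,\mathrm{Op}(a)]v_-,v_-\rangle|\le C_\rho+o(1)$, the sharp Gårding inequality gives
$$\|\mathrm{Op}(e)v_-\|^2\le C_\rho\alpha+o(1).$$

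Now put $V=\mathrm{Op}(\Gamma)v_-$. We have $\{r,\Gamma\}=O(1)$, and $\alpha^2\partial_x\Gamma$ is a cutoff of the type just considered. As in Lemma 7, we obtain
$$h^{-1}\|PV\|\le C_\rho\alpha^{-1/2}+o(1),\qquad\|D_xV\|\le C\alpha\|V\|+o(1).\tag{3.2}$$

Let $\beta(x)=\beta_0(x/(Kh^{2/3}))$, where $\beta_0$ is nondecreasing, equals $x$ on $[0,1]$, and is constant on $[2,\infty)$. Integration by parts gives
$$2\,\mathrm{Re}\langle PV,\beta\partial_xV+\tfrac12\beta'V\rangle=\int\Big(2\beta'|D_xV|^2-\tfrac{h^2}2\beta'''|V|^2\Big)-\langle\beta(\partial_xR)V,V\rangle.$$
The boundary terms vanish for either boundary condition, because $\beta(0)=\beta''(0)=0$.

The term $-\langle\beta(\partial_xR)V,V\rangle$ is at least $\frac\rho4\int\beta|V|^2-o(1)$. Also $h^2|\beta'''|\le CK^{-3}\beta$, so the $\beta'''$ term is absorbed if $K=K(\rho)$ is large. Poincaré's inequality on $[0,Kh^{2/3}]$ now gives
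$$\|V\|^2\le C_\rho\int\big(\beta'|D_xV|^2+\beta|V|^2\big)\le C_\rho h^{-1}\|PV\|\,\|D_xV\|+o(1).$$
By (3.2), the right side is at most $C_\rho\alpha^{1/2}\|V\|+o(1)$. ∎

### 3.4. Proof of Proposition 5

We estimate $h^\delta\|v\|_q$ over three sets of times. On an interval $|t-t_0|\le c_0T$, the difference $v-\mathrm{Op}(\chi_S)v$ is covered by Lemma 2 once $\varepsilon$ is small. These differences contribute a constant that depends on the scales but is not multiplied by $A$.

*The set $|\kappa|\le\rho$.* It has at most $3J$ components. Cover it by $O(\rho^{-1/J})$ intervals $|t-t_0|\le c_0T$, with $\rho\le T\le\rho^{1/J}$, on which $|\kappa|\le C\rho$. Since $\kappa$ has bounded degree, the same bound holds for $|t-t_0|\le4T$.

Apply Lemmas 7 and 8(a) with $\alpha=\rho$. The main terms sum to $CA\rho^{s/4-s/12}$. Fix $\rho$ so that this is at most $A/4$.

*The set $\kappa\le-\rho$.* Take $\alpha\ll\rho$ and $T=\alpha/2$. Cover the set by $O(1/\alpha)$ boundedly overlapping intervals $|t-t_0|\le c_0T$. Lemma 8(b), with $\chi_-=1$ where $\kappa\le-3\rho/4$, gives
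$$\sum_S\big(T^{-1}\|\mathrm{Op}(\tilde\chi_S)v\|^2+T\big)\le C_\rho+o(1).$$
Since $\ell^2\subset\ell^q$, the main terms of Lemma 7 contribute $C_\rho\alpha^{s/4}A$. Fix $\alpha$ so that this is at most $A/4$.

*The set $\kappa\ge\rho$.* At a point of this set, apply Lemma 6 with new scales: $T$ is small in terms of $\rho$, and $\alpha=T\kappa(t_0)$. Then $\kappa^*=1+O((T+\varepsilon)/\rho)$, so Proposition 4 applies. It bounds $v$ microlocally in a neighbourhood of $(0,t_0,y_0;-|\eta_0|^2,\eta_0)$ whose size depends only on $\rho$. With a partition of unity and Lemma 2, this set contributes a constant.

Now fix $\varepsilon$ and $h_0$ so that the $o(1)$ terms total at most $(1+A)/4$ for $h\le h_0$. For $h\ge h_0$ use (2.2). We obtain $A\le C'+\frac34A$, with $C'$ independent of $h_1$. ∎

## 4. The normal form

We begin the proof of Proposition 4.

### 4.1. Reduction to a smooth family

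It suffices to prove the following statement.

> $(*)$ If $p^\sigma$ depends smoothly on $\sigma$ and $p^0=p_1$, then (3.1) holds for $p^\sigma$, uniformly for small $\sigma\ge0$, with some cutoff equal to $1$ near the origin.

Indeed, take cutoffs $\chi_k$ equal to $1$ near the origin, with supports shrinking to it, such that $\chi_l=1$ near the support of $\chi_k$ for $l<k$. There are constants $C_k$, uniform for $p$ near $p_1$, such that
$$\|\mathrm{Op}(\chi_k)u\|_q\le C_k\big(\|\mathrm{Op}(\chi_l)u\|_q+h^{-\delta}[u]\big)\qquad(l<k).$$
If Proposition 4 fails, there are symbols $p^{(k)}$ with $|p^{(k)}-p_1|_k\le e^{-k}$ for which (3.1) fails with the cutoff $\chi_k$ and the constant $kC_k$. The family
$$p^\sigma=p_1+\sum_k\phi\big(10k^2(\sigma-1/k)\big)\,(p^{(k)}-p_1)$$
is smooth and contradicts $(*)$.

Fix a smooth family $p=p^\sigma=\xi^2+r$.

### 4.2. A generator preserving both boundary conditions

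Melrose's theorem ([Me1]; [Hö, §21.4]) concerns hypersurfaces $\{f=0\}$ and $\{g=0\}$ in a symplectic manifold. Suppose that at a common point $df$ and $dg$ are independent, $\{f,g\}=0$, $\{f,\{f,g\}\}\ne0$ and $\{g,\{g,f\}\}\ne0$. Then in suitable local symplectic coordinates the hypersurfaces are $\{X_1=0\}$ and $\{\Xi_1^2-X_1-\Xi_2=0\}$.

**Lemma 9.** *Near the origin there are smooth real functions $a,b$ of $(\sigma,z,\zeta')$, with $b=\partial_xa=0$ at $x=0$, such that $g=a+b\xi$ satisfies*
$$\partial_\sigma p+\{g,p\}=-2(\partial_xb)p+k_0+k_1\xi.\tag{4.1}$$
*Here $k_0$ and $k_1$ are functions of $(\sigma,z,\zeta')$ that vanish on $\{x\ge0,\ r\le0\}$.*

*Proof.* Add a variable $\sigma^*$ dual to $\sigma$, and apply Melrose's theorem to $\{x=0\}$ and $\{p=0\}$. The functions $\Xi_2$ and $X_i,\Xi_i$ for $i\ge3$ Poisson commute with both model defining functions.

At the origin, the common kernel of their differentials is spanned by $H_x$, $H_p$ and $H_{\{p,x\}}$. This span is that of $\partial_\xi$, $\partial_x$ and $\partial_t-(\partial_\sigma p)\partial_{\sigma^*}$, so it does not contain $\partial_{\sigma^*}$. Hence one of these functions has a level set of the form $\sigma^*+g_1(\sigma,z,\zeta)=0$. The commutation relations say that
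$$\partial_\xi g_1=0\ \text{ on }x=0,\qquad\partial_\sigma p+\{g_1,p\}=0\ \text{ on }p=0.$$

Write $g_1=g_1|_{x=0}+xg_2$. By the Malgrange preparation theorem, replace $g_2$ by its remainder modulo $p$. This gives $g=a+b\xi$ with $b|_{x=0}=0$, and the equation on $p=0$ is unchanged.

Expanding the bracket gives (4.1), with $k_1=\{b,r\}-2\partial_xa$. Evaluating at $\xi=\pm\sqrt{-r}$ shows that $k_0=k_1=0$ for $r\le0$. In particular, $\partial_xa|_{x=0}$ vanishes where $r|_{x=0}\le0$.

Finally, replace $a$ by $a-x\,\partial_xa|_{x=0}$. Since $\partial_xr>0$, nothing changes on $\{x\ge0,\ r\le0\}$. ∎

### 4.3. Quantization

Multiply $a$ and $b$ by a cutoff equal to $1$ on a neighbourhood $\mathcal O$ of the origin. Modify $r$ outside $\mathcal O$ so that it is bounded with all derivatives, and use its Weyl quantization. On functions microlocalized in $\mathcal O$ this changes $P$ by $O(h)$. Put
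$$G=a^w+b^wD_x,\qquad|||u|||=\|u\|+\|D_xu\|.$$

The equation $(D_\sigma+G)u_\sigma=0$ is symmetric hyperbolic in $(\sigma,x)$, with values in $L^2_{z'}$. Its propagator is uniformly bounded for $\|\cdot\|$ and for $|||\cdot|||$. It commutes with $1_{x>0}$, because $b|_{x=0}=0$.

Since also $\partial_xa|_{x=0}=0$, each of $u|_{x=0}$ and $\partial_xu|_{x=0}$ satisfies its own homogeneous evolution equation. So the propagator preserves admissibility.

Let $\epsilon_0$ be small; it will be fixed in Lemma 11. Let $\chi,\chi'$ be cutoffs supported in $\mathcal O$ and within $\epsilon_0/2$ of the origin. We take $\chi=1$ near the origin and $\chi'=1$ near the support of $\chi$.

Let $\sigma_1$ be small, and let $[u]=1$ for $p^{\sigma_1}$. Solve the equation backwards from $u_{\sigma_1}=\mathrm{Op}(\chi)u$.

**Lemma 10.** *For $0\le\sigma\le\sigma_1$,*
$$\|Pu_\sigma\|+|||(1-\mathrm{Op}(\chi'))u_\sigma|||\lesssim h.$$

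*Proof.* Put $Z=\|Pu_\sigma\|+h$ and $V=(1-\mathrm{Op}(\chi'))u_\sigma$. Let $\underline V$ be the extension of $V$ by zero.

For fixed $K$ and $\sigma_1$ small in terms of $K$, Egorov's theorem gives $\phi(D_x/K)\underline V=O(h^\infty)$. Extension by zero maps $H^1(\mathbb R_+)$ to $H^{1/4}(\mathbb R)$, so
$$\|(1-\phi(D_x/K))\underline V\|\le CK^{-1/4}|||V|||.$$
Since $R$ is bounded, $|||V|||\le C(\|V\|+\|PV\|)$. Taking $K$ large gives $|||V|||\lesssim Z$.

Next, on $x\ge0$ the symbols $k_i\chi'$ vanish for $r\le0$, and therefore vanish to infinite order at $r=0$. Modulo $O(h^\infty)$, each is a sum $\sum\varrho^2k_\varrho$ over dyadic $h^{1/10}\le\varrho\lesssim1$. Here $k_\varrho$ is bounded in $C_c^\infty$ and supported where $r\approx\varrho$.

The function $W=\mathrm{Op}(k_\varrho)u_\sigma$ satisfies
$$\|PW\|\lesssim Z,\qquad\langle RW,W\rangle\ge c\varrho\|W\|^2-O(h^\infty).$$
The boundary term $h^2\langle\partial_xW,W\rangle_{x=0}$ in Green's formula vanishes in the Dirichlet case. In the Neumann case $\partial_xW=\mathrm{Op}(\partial_xk_\varrho)u_\sigma$ at $x=0$, so the trace inequality bounds it by $Ch|||W|||$. Hence $|||W|||\lesssim Z/\varrho$.

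Summing in $\varrho$ and using the bound for $V$, we get $|||\mathrm{Op}(k_i)u_\sigma|||\lesssim Z$. By (4.1),
$$\tfrac ih(D_\sigma+G)Pu_\sigma=-2(\partial_xb)^wPu_\sigma+\mathrm{Op}(k_0)u_\sigma+D_x\mathrm{Op}(k_1)u_\sigma+O_{L^2}(h).$$
The right side is $O(Z)$. Gronwall's inequality gives $Z\lesssim h$. ∎

Let $\mathcal F$ be the propagator from $0$ to $\sigma_1$, and from now on write $\sigma$ for $\sigma_1$. The function $v=\mathrm{Op}(\chi')u_0$ satisfies $[v]\lesssim1$ for the model $p_1$. Moreover
$$\mathrm{Op}(\chi)u=\mathrm{Op}(\chi')\mathcal Fv+O_{H^1_h}(h).$$
So it suffices to bound $\mathcal Fv$ in $L^q(\Omega)$, where $\Omega=\{x\ge0,\ |z|\le\epsilon_0\}$. In doing so we may discard parts of $v$ that are $O(h)$ for $|||\cdot|||$.

### 4.4. Gallery modes

Let $e_j$ be the normalized eigenfunctions of $D_x^2+x$ on the half-line, with eigenvalues $E_j$. For either boundary condition, the classical Airy asymptotics give
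$$e_j(x)=c_j\int e^{i(\xi^3/3+\xi(x-E_j))/h}\,d\xi,\tag{4.2}$$
$$|c_j|\approx h^{-1/2}E_j^{-1/4},\qquad E_j\approx(hj)^{2/3},\qquad E_{j+1}-E_j\approx hE_j^{-1/2}.$$
By this spacing and Ingham's inequality, for every interval $I$ with $|I|\lesssim\theta$,
$$\theta^{-1}\int_I\Big|\sum_{E_j\lesssim\theta^2}b_je^{-i\omega E_j/h}\Big|^2d\omega\lesssim\sum|b_j|^2.\tag{4.3}$$

Expand $v$ in the $e_j$, take the semiclassical Fourier transform in $z'$, and put $\mu=\tau+|\eta|^2+E_j$. Then $\|(1+|\mu|/h)\hat v\|\lesssim1$. The part with $|\mu|\ge\epsilon_0$ or $|\zeta'|\ge\epsilon_0$ can be discarded. By Minkowski's inequality and Cauchy–Schwarz in $\mu$, it remains to prove
$$\|\mathcal Fv\|_{L^q(\Omega)}\lesssim h^{-\delta}\|f\|\tag{4.4}$$
for functions of the form
$$v=h^{-d/2}\sum_je_j(x)\int e^{i(y\cdot\eta+t(\mu-E_j-|\eta|^2))/h}f_j(\eta)\,d\eta.$$
Here $\mu$ is fixed, $|\mu|,|\eta|,E_j\lesssim\epsilon_0$, and $\|f\|^2=\sum\|f_j\|^2$.

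For bounded $\zeta$, the WKB construction gives $\mathcal Fe^{iz\cdot\zeta/h}=e^{i\Phi/h}\mathsf a+O(h^\infty)$. The amplitude $\mathsf a$ is bounded in $C^\infty$, and
$$\partial_\sigma\Phi+g(\sigma,z,\partial_z\Phi)=0,\qquad\Phi|_{\sigma=0}=z\cdot\zeta.$$
At $x=0$ this equation does not involve $\partial_x\Phi$, so $\Phi|_{x=0}$ is independent of $\xi$. Its $x$-derivative at $x=0$ is a linear homogeneous equation for $\partial_x\Phi$. Thus $\partial_x\Phi|_{x=0}$ is linear in $\xi$. Therefore
$$\begin{aligned}\Psi&:=\Phi(z;\xi,\mu-E-|\eta|^2,\eta)+\xi^3/3-\xi E\\&=\psi(z',E,\eta)+c(z',E,\eta)\,x\xi+\xi^3/3-\xi E+x^2O(\sigma),\end{aligned}\tag{4.5}$$
where
$$\psi=y\cdot\eta+t(\mu-E-|\eta|^2)+O(\sigma),\qquad c=1+O(\sigma).$$
These bounds do not depend on $\epsilon_0$.

Let $\theta_0=h^{1/3-\epsilon_1}$, where $\epsilon_1=\epsilon_1(n)>0$ will be fixed in Section 6. Suppose that $\theta\ge\theta_0$ and that all the modes present satisfy $E_j\le5\theta^2$. Inserting $\phi(\xi/10\theta)$ in (4.2) changes $e_j$ by $O(h^\infty)$ on $x\ge0$. So on $\Omega$, modulo $O(h^\infty)$,
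$$\mathcal Fv=h^{-d/2}\sum_jc_j\iint e^{i\Psi(z,\xi,E_j,\eta)/h}\,\mathsf a\,\phi(\xi/10\theta)f_j(\eta)\,d\xi\,d\eta.\tag{4.6}$$

We have $\partial_\xi\Psi=\xi^2-E+x(1+O(\sigma))$. Integration by parts in $\xi$ shows that (4.6) is $O(h^\infty)$ for $x\ge6\theta^2$. It also shows that for $|x|\le20\theta^2$ the cutoff in $\xi$ may be widened, with error $O(h^\infty)$.

## 5. High modes

Let $\theta\ge\theta_0$ be dyadic and put $L=\theta^3/h\ge h^{-3\epsilon_1}$. Consider the modes with $\theta^2<E_j\le4\theta^2$.

Absorb the bounded factors $c_j(h\theta)^{1/2}$ into $f_j$. Insert in (4.6) a fixed smooth cutoff in $\eta$, and one in $E_j/\theta^2$ supported in $(\frac12,5)$. Call the resulting operator $U$. We shall prove that, for every $\epsilon>0$,
$$\|U\|^2_{L^2\to L^q(\Omega)}\lesssim h^{-2\delta}\big(\theta^\vartheta+h^{-\epsilon}L^{-d\vartheta/2}\big),\qquad\vartheta=\frac2{(3n+2)(n-1)}.\tag{5.1}$$
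For $\epsilon\ll\epsilon_1$, the square roots of these bounds sum over $\theta$ to $O(h^{-\delta})$.

### 5.1. Tangential dispersion

Let $U(z')f$ be the function $x\mapsto\phi(x/10\theta^2)Uf(x,z')$ in $L^2(\mathbb R)$.

**Lemma 11.** *If $\epsilon_0$ is small, $C_1$ is large, $|z'|,|\tilde z'|\le2\epsilon_0$, and $T=|t-\tilde t|\ge C_1\theta$, then*
$$\|U(z')U(\tilde z')^*\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\lesssim(hT)^{-d/2}.$$
*The kernel of this operator is $O\big(\theta h^{-1}(hT)^{-d/2}\big)$.*

*Proof.* **Step 1: the normal variables.** Replace $x,\xi,E_j$ by $\theta^2x,\theta\xi,\theta^2\lambda_j$. By (4.5),
$$\Psi/h=\psi/h+L\big(cx\xi+\xi^3/3-\xi\lambda+O(\theta)\big),\qquad c=c(z',0,\eta).$$
Apply the unitary Fourier transform in $x$ with kernel $\theta(L/2\pi)^{1/2}e^{-iLx\rho}$. The result is negligible unless $|\rho|\lesssim1$. So the kernel bound follows from the operator bound by Bernstein's inequality.

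The phase is nondegenerate in $(x,\xi)$. Since $(h\theta)^{-1/2}\theta^2L^{-1/2}=1$, stationary phase gives
$$\widehat{U(z')f}(\rho)=h^{-d/2}\sum_j\int e^{i\psi(z',\theta^2\lambda_j,\eta)/h+iLB}\,\mathsf a_1f_j\,d\eta,\qquad B=\frac{\rho^3}{3c^3}-\frac{\rho\lambda_j}c+O(\theta).$$
Here and below the amplitudes are bounded in $C_c^\infty$, and we omit $O(h^\infty)$ errors.

**Step 2: the tangential variables.** The kernel of the composition is a sum over $j$ of integrals in $\eta$. Their phase is
$$(y-\tilde y)\cdot\eta+(t-\tilde t)(\mu-\theta^2\lambda-|\eta|^2)+O(\sigma|z'-\tilde z'|)+\theta^3(B-\tilde B).$$
It is nonstationary unless $|y-\tilde y|\lesssim T$. In that case its Hessian is definite and of size $T$, so stationary phase produces the factor $(hT)^{-d/2}$.

Expand the critical value in the small parameters $\theta^2\lambda$ and $\theta^3/T$. It equals
$$\text{const}+\theta^3\big(\mathcal N\lambda+(B-\tilde B)|_{\eta=\eta_0}+O(\theta)\big),\qquad|\mathcal N|\approx T/\theta,$$
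where $\eta_0$ and $\mathcal N$ depend only on $z'$ and $\tilde z'$.

Remove the cubic terms in $\rho$ and $\tilde\rho$, which are unimodular multipliers, and dilate $\rho,\tilde\rho$ by $c,\tilde c$. It remains to bound on $L^2(\mathbb R)$ the kernel
$$k(\rho,\tilde\rho)=\sum_je^{iL((\mathcal N+\tilde\rho-\rho)\lambda_j+\theta S(\rho,\tilde\rho,\lambda_j))}\,\mathsf a_2(\rho,\tilde\rho,\lambda_j).$$
Here $S$ is bounded in $C^\infty$, independently of $\epsilon_0$. By hypothesis $|\mathcal N|$ is large and $\theta|\mathcal N|\lesssim\epsilon_0$.

**Step 3: the sum over modes.** If $L\le|\mathcal N|$, then $L\theta\lesssim1$. Absorb $e^{iL\theta S}$ into the amplitude, expand the amplitude in a Fourier series in $(\rho,\tilde\rho)$, and apply (4.3).

Suppose now that $\Lambda=L/|\mathcal N|\ge1$. The Airy phase function provides a smooth $\mathcal J(\lambda)=\frac43\lambda^{3/2}+O(1/L)$ with $\mathcal J(\lambda_j)=2\pi j/L$. Poisson summation gives $k=\sum_{m\in\mathbb Z}k_m$, where
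$$k_m=\frac L{2\pi}\int e^{iL((\mathcal N+\tilde\rho-\rho)\lambda-m\mathcal J(\lambda)+\theta S)}\,\mathsf a_2\,\mathcal J'\,d\lambda.$$
If $m\mathcal J'(\lambda)=\mathcal N$ has no solution in $[\frac14,6]$, the derivative of the phase is $\gtrsim L(|m|+|\mathcal N|)$. These terms are negligible in total.

Otherwise call the solution $\lambda_m^*$; then $|m|\approx|\mathcal N|$. Stationary phase gives, up to a constant unimodular factor,
$$k_m=\Lambda^{1/2}e^{iL\lambda_m^*(\tilde\rho-\rho)}e^{i\Lambda\Theta_m}\,\mathsf b_m,$$
$$\Theta_m=\frac{|\mathcal N|\,(\rho-\tilde\rho)^2}{2m\mathcal J''(\lambda_m^*)}+O\big(\theta|\mathcal N|+|\mathcal N|^{-1}\big).$$
For small $\epsilon_0$ and large $C_1$ we have $|\partial_\rho\partial_{\tilde\rho}\Theta_m|\approx1$. Hörmander's $L^2$ theorem then gives $\|k_m\|\lesssim1$.

Finally, $L|\lambda_m^*-\lambda_{m'}^*|\approx\Lambda|m-m'|$. So for large $|m-m'|$, integration by parts gives
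$$\|k_m^*k_{m'}\|+\|k_mk_{m'}^*\|\lesssim|m-m'|^{-10}.$$
The Cotlar–Stein lemma completes the proof. ∎

### 5.2. A fixed-time bound

Widen the cutoff in $\xi$ to $\phi(\xi+t)$ before applying $\mathcal F$, and call the result $u$. For $|x|\le20\theta^2$ and small $z'$, it agrees with $Uf$ modulo $O(h^\infty)$.

Substitute $\xi=\omega_0-t$ and put $\omega=(\omega_0,\eta)$, $X=(x,y)$. The model solution takes the form (2.4) with $m=d+1$, with phase
$$\varphi_0=\tfrac13(\omega_0-t)^3+x(\omega_0-t)+y\cdot\eta+t(\mu-|\eta|^2),$$
and with data
$$g=\theta^{-1/2}\phi(\omega_0)\sum_je^{-i\omega_0E_j/h}f_j(\eta).$$
The cutoffs in $E_j$ and $\eta$ are included in $f_j$ here. Applying $\mathcal F$ by the WKB method gives $u=\mathcal Eg+O(h^\infty)$, with phase $\varphi=\varphi_0+O(\sigma)$ and an amplitude that is elliptic in the region considered.

We claim that for each fixed $C$ and small $t$, locally in $y$,
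$$\|\phi(D_x/C\theta)\,\phi(x/C\theta)\,u(t)\|_{L^2_X}\lesssim\|f\|.\tag{5.2}$$

Expand $g$ in $1$-packets, with labels $\omega_\nu=(\omega_{\nu,0},\eta_\nu)$ and $v_\nu=(v_{\nu,0},v_\nu')$. These packets have phase space width $h^{1/2}$, which is smaller than $\theta$ by a power of $h$. So a packet contributes to (5.2) only if, for some $y$,
$$\partial_x\varphi(z,\omega_\nu)=O(\theta),\qquad\partial_\eta\varphi(z,\omega_\nu)=v'_\nu+O(\theta)\qquad\text{at }z=(0,t,y).$$
Now $(\partial_x\varphi,\partial_\eta\varphi)=(\omega_0-t,\,y-2t\eta)+O(\sigma)$. Hence, given $(\eta_\nu,v'_\nu)$, these conditions confine $\omega_{\nu,0}$ to an interval of length $O(\theta)$.

By (4.3) in $\omega_0$ and Parseval's identity in $\eta$, the contributing coefficients have $\ell^2$ norm $O(\|f\|)$. Now (2.5) gives (5.2).

### 5.3. Slabs

Let
$$S_k=\Omega\cap\{x\le6\theta^2,\ k\theta\le t<(k+1)\theta\},\qquad U_k=1_{S_k}U,\qquad\bar q=q_{d+1}.$$

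At each fixed time $\mathcal E$ is an elliptic Fourier integral operator. Hence $u$ solves, locally and modulo $O(h^\infty)$, a pseudodifferential equation $(D_t+H(t,X,D_X))u=0$. The principal symbol of $H$ is real and equals $\xi^2+|\eta|^2+x-\mu+O(\sigma)$.

Let $\mathcal E_k$ be the usual parametrix for this equation, acting on the Fourier transform of the localized data $u(k\theta)$. Its phase $\varphi_k$ equals $X\cdot\omega$ at $t=k\theta$. So it satisfies the hypotheses of §2.2 at scale $\theta$, after translation in $t$. Let $\tilde{\mathcal E}_k$ be the parametrix for the adjoint equation, which has the same phase.

Expand the data in $\theta$-packets, with coefficients $a_\nu$ and frequencies $\omega_\nu=(\xi_\nu,\eta_\nu)$. Write $\nu\sim z$ if
$$|\partial_\omega\varphi_k(z,\omega_\nu)-v_\nu|\le h^{-\epsilon}\ell.$$
We take $\epsilon\ll\epsilon_1$, so that $h^{-\epsilon}\ell\ll\theta^2$.

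Suppose $\nu\sim z=(t,X)\in S_k$, and let $B_z$ be the ball of radius $Ch^{-\epsilon}\ell$ about $X$. The pairing of $u$ with a solution of the adjoint equation is conserved, so
$$a_\nu=\langle1_{B_z}Uf(t),\,\tilde{\mathcal E}_k\gamma_\nu(t)\rangle+O(h^\infty)\|f\|.\tag{5.3}$$
The function $U(z')f$ has normal frequency $O(\theta)$, and the packet has normal frequency $\xi_\nu+O(\theta)$. So $a_\nu$ is negligible unless $|\xi_\nu|\le C\theta$.

Let $\mathbb T_k$ be the set of $\nu$ with $|\xi_\nu|\le C\theta$ and $\nu\sim z$ for some $z\in S_k$. Define
$$\mathcal A_kf=(a_\nu)_{\nu\in\mathbb T_k},\qquad\mathcal S_ka=1_{S_k}\sum_{\nu\in\mathbb T_k}a_\nu\mathcal E_k\gamma_\nu.$$
Then $U_k=\mathcal S_k\mathcal A_k+O(h^\infty)$. The packets of $\mathbb T_k$ start in $|x|\lesssim\theta$, so (5.2) gives $\|\mathcal A_k\|_{L^2\to\ell^2}\lesssim1$.

**A single slab.** By (2.5), $\|U_k\|_{2\to\bar q}\lesssim h^{-1/\bar q}$. The frequencies in $\mathbb T_k$ fill a set of measure $O(\theta)$, so $\|U_k\|_{2\to\infty}\lesssim h^{-(n-1)/2}\theta^{1/2}$. Since $1/q=(1-\vartheta)/\bar q$,
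$$\|U_k\|_{2\to q}\lesssim h^{-\delta}\theta^{\vartheta/2}.\tag{5.4}$$

**Distant slabs.** On sequences indexed by $\mathbb T_k$ define
$$\|a\|_{\mathcal B_k}=\sup_{z\in S_k}\|1_{\nu\sim z}\,a\|_2.$$
Then $h^C\|a\|_2\le\|a\|_{\mathcal B_k}\le\|a\|_2$. If $M_0$ is large, then $\mathfrak m\lesssim\|a\|^2_{\mathcal B_k}$ on $S_k$. So Lemma 3 gives
$$\|\mathcal S_ka\|_{\bar q}\lesssim h^{-1/\bar q-\epsilon}\|a\|_2^{1-\beta}\|a\|_{\mathcal B_k}^{\beta},\qquad\beta=1-\frac2{\bar q}=\frac2{n+1}.$$
Equivalently, $\mathcal S_k$ maps the real interpolation space $(\ell^2,\mathcal B_k)_{\beta,1}$ to $L^{\bar q}$, with norm $O(h^{-1/\bar q-\epsilon})$.

Let $|k-l|\ge2C_1$, $z\in S_k$ and $\tilde z\in S_l$. By (5.3), the $L^2$ boundedness of $\tilde{\mathcal E}_k$, Lemma 11, and Cauchy–Schwarz in $y$ and $\tilde y$,
$$\|1_{\nu\sim z}\,\mathcal A_k\mathcal A_l^*\,1_{\nu\sim\tilde z}\|\lesssim(h^{-\epsilon}\ell)^d\,(h\theta|k-l|)^{-d/2}=h^{-d\epsilon}|k-l|^{-d/2}.$$
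The unit ball of $\mathcal B_l^*$ is the convex hull of the $\ell^2$ unit vectors supported in the sets $\{\nu\sim\tilde z\}$. So the same bound holds for $\mathcal A_k\mathcal A_l^*:\mathcal B_l^*\to\mathcal B_k$.

This operator is also bounded on $\ell^2$. By interpolation it maps $(\ell^2,\mathcal B_l^*)_{\beta,\infty}$ to $(\ell^2,\mathcal B_k)_{\beta,\infty}$, with norm $O(h^{-d\epsilon}|k-l|^{-d/(n+1)})$.

The first of these spaces is the dual of $(\ell^2,\mathcal B_l)_{\beta,1}$. The second embeds in $(\ell^2,\mathcal B_k)_{\beta,1}$ with norm $O(\log(1/h))$, because the two endpoint norms differ by at most a power of $h$. Hence
$$\|U_kU_l^*\|_{\bar q'\to\bar q}\lesssim h^{-2/\bar q-C\epsilon}|k-l|^{-d/(n+1)}.$$
Lemma 11 also gives
$$\|U_kU_l^*\|_{1\to\infty}\lesssim h^{-(n-1)}\,\theta(h/\theta)^{d/2}|k-l|^{-d/2}.$$
Interpolating between these two bounds,
$$\|U_kU_l^*\|_{q'\to q}\lesssim h^{-2\delta-C\epsilon}\big(\theta(h/\theta)^{d/2}\big)^\vartheta|k-l|^{-ds}.$$

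**Summation.** By (2.1), the $\ell^{q/2}$ norm of $|k|^{-ds}$ over $1\le|k|\le1/\theta$ is $O(\theta^{-2s/3})$. Also $2s/3=(d+1)\vartheta$. Young's inequality therefore bounds the distant part of $UU^*$ by
$$h^{-2\delta-C\epsilon}(h/\theta^3)^{d\vartheta/2}.$$
The terms with $|k-l|<2C_1$ are bounded by (5.4). This proves (5.1).

## 6. Low modes

It remains to prove (4.4) for the modes with $E_j\le\theta_0^2$, on the region $0\le x\le6\theta_0^2$. Normalize $\|f\|=1$. Write $\lessapprox$ for an inequality up to a factor $h^{-C\epsilon_1}$, with $C$ independent of $\epsilon_1$. The number of these modes is $\lessapprox1$.

Put $c(z',\eta)=c(z',0,\eta)$. Let $\mathsf a_0(z',\eta)$ be the value of $\mathsf a$ at $x=\xi=E=0$, multiplied by a fixed cutoff. We have $\theta_0^4/h\lessapprox h^{1/3}$. So by (4.5), the $\xi$-integral in (4.6), including the factor $c_j$, equals
$$\mathsf a_0\,e_j(c(z',\eta)x)+\text{error}.$$
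In any fixed $C^M_{z',\eta}$ norm, the main term is $\lessapprox h^{-1/3}$ and the error is $\lessapprox1$.

Let $\mathcal E_j$ be the operator (2.4) in the variables $z'$, with $m=d$, phase $\psi(z',E_j,\eta)$ and amplitude $\mathsf a_0$. By (2.5) and interpolation,
$$\|\mathcal E_jg\|_q\lesssim h^{-ds/2}\|g\|,\tag{6.1}$$
and the same holds for any amplitude bounded in $C^M$. Note that
$$h^{-1/3}\,(h^{2/3})^{1/q}\,h^{-ds/2}=h^{-\delta}.$$
So the error above contributes $\lessapprox h^{-\delta+1/3}$, and we drop it.

Expand $f_j=\sum a_{j\nu}\gamma_\nu$ in $1$-packets, with frequencies $\eta_\nu$. Since $E_j\le h^{1/2}$, the weights $w_\nu$ for different $j$ are comparable, and we use those for $E=0$. Two tubes separate at speed $\approx|\eta_\nu-\eta_{\nu'}|$, so
$$\int w_\nu w_{\nu'}\,dz'\lesssim h^{d/2}\big(1+h^{-1/2}|\eta_\nu-\eta_{\nu'}|\big)^{-1}.\tag{6.2}$$

### 6.1. Small coefficients

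**Lemma 12.** *If $\|a\|_2\le1$ and $\|a\|_\infty\le h^{1/100}$, then*
$$\Big\|\mathcal E_j\sum a_\nu\gamma_\nu\Big\|_q\lesssim h^{-ds/2+c}$$
*for any amplitude bounded in $C^M$. Here $c>0$ and $M$ depend only on $n$.*

*Proof.* Expand $\int\mathfrak m^2$. For pairs with $|\eta_\nu-\eta_{\nu'}|\ge Kh^{1/2}$ use (6.2). For the other pairs use the bound on $\|a\|_\infty$. This gives
$$\int\mathfrak m^2\lesssim h^{d/2}\big(K^{-1}+K^dh^{1/50}\big).$$
Optimizing in $K$ bounds this by $h^{d/2+3c'}$, where $3c'=1/(50(d+1))$.

Hence $Y=\{\mathfrak m>h^{c'}\}$ has measure $O(h^{d/2+c'})$. On $Y$, Hölder's inequality and (2.5) give the bound $h^{-ds/2+c'(1/q-1/q_d)}$. Off $Y$, Lemma 3 improves the $L^{q_d}$ bound in (2.5) by a power of $h$, and we interpolate with the $L^2$ bound. ∎

Apply Lemma 12 for each $j$ and each $x$. The coefficients with $|a_{j\nu}|\le h^{1/100}$ contribute $\lessapprox h^{-\delta+c}$, which is acceptable if $\epsilon_1$ is small. We keep only the other coefficients. They satisfy
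$$\sum_{j,\nu}|a_{j\nu}|\le h^{-1/100}.$$

Call a term *negligible* if it is pointwise
$$\lessapprox h^{1/10}\,h^{-1/3-d/4}\sum|a_{j\nu}|w_\nu.$$
Such a term has $L^q$ norm $\lessapprox h^{-\delta+9/100}$.

### 6.2. Reduction to one cap

Group the frequencies $\eta_\nu$ into cubes $Q$ of side $h^{2/5}$, with centres $\eta_Q$. By (2.6), replacing $c(z',\eta)$ by $c(z',\eta_Q)$ costs a negligible term. We are left with $\sum_Qu_Q$, where
$$u_Q=\sum_je_j\big(c(z',\eta_Q)x\big)F_{jQ}(z'),\qquad F_{jQ}=\mathcal E_j\sum_{\eta_\nu\in Q}a_{j\nu}\gamma_\nu.$$

Expand the square of $\sum u_Q$ in $L^{q/2}$. By (2.6) and (6.2), the products from nonadjacent cubes contribute $\lessapprox h^{-2\delta+1/(5q)-1/50}$ in total. Since $q<5$, for small $\epsilon_1$ we obtain
$$\Big\|\sum u_Q\Big\|_q^2\lesssim\sum\|u_Q\|_q^2+h^{-2\delta}.\tag{6.3}$$

### 6.3. One cap

We need a one-dimensional Strichartz estimate. For $\theta\gtrsim h^{1/3}$,
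$$\Big(\frac1\theta\int_0^{2\theta}\!\!\int_0^\infty\Big|\sum_{E_j\approx\theta^2}b_je^{-i\varsigma E_j/h}e_j(x)\Big|^qdx\,d\varsigma\Big)^{1/q}\lesssim(h\theta)^{-s/2}\|b\|_2.\tag{6.4}$$

To prove it, insert $\phi((\xi+\varsigma)/C\theta)$ in (4.2), with $C$ large. For every $M$ the error is
$$O\big((\theta/h)^{1/2}(\theta^3/h)^{-M}(1+x/\theta^2)^{-2}\big).$$
There are $O(\theta^3/h)$ modes, so the errors satisfy (6.4).

In the main term substitute $\xi=\omega-\varsigma$. Up to a unimodular factor, it becomes a free semiclassical Schrödinger solution in the variables $(\varsigma,x+\varsigma^2)$. By (4.3) its mass is $O(\|b\|_2^2)$. Interpolating mass conservation with the $L^6$ Strichartz estimate gives (6.4).

Now split $u_Q=\sum_\theta u_{Q,\theta}$ according to $E_j\approx\theta^2$, with dyadic $h^{1/3}\lesssim\theta\le\theta_0$. Use the coordinates $(t,Y)$, where $Y=\partial_\eta\psi(z',0,\eta_Q)$. Then
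$$\psi(z',E,\eta)=\psi(z',0,\eta_Q)+Y\cdot(\eta-\eta_Q)+E\,\partial_E\psi(z',0,\eta_Q)+O\big((|\eta-\eta_Q|+E)^2\big).$$

Increase $t$ by $\varsigma\in[0,\theta]$, keeping $Y$ fixed. The phase changes by a quantity independent of $(E,\eta)$, plus
$$-\tilde c\,\varsigma E+O(\theta_0^4+\theta_0h^{4/5}),\qquad\tilde c=\tilde c(t,Y)=1+O(\sigma).$$
The remainder divided by $h$ is $O(h^{1/10})$, and so are its derivatives with respect to $h^{-1/2}\eta$. The amplitude $\mathsf a_0$ and the factor $c$ change by $O(\theta_0)$. Hence by (2.6), up to a negligible term,
$$|u_{Q,\theta}(x,t+\varsigma,Y)|=\Big|\sum_{E_j\approx\theta^2}e^{-i\tilde c\varsigma E_j/h}\,e_j(cx)\,F_{jQ}(t,Y)\Big|,$$
where $c$ and $\tilde c$ are evaluated at $(t,Y)$.

Average the $q$-th power over $\varsigma$ and apply (6.4) for each $(t,Y)$. Then use Minkowski's inequality and (6.1). Apart from negligible terms,
$$\|u_{Q,\theta}\|_q\lesssim(h\theta)^{-s/2}\Big(\sum_j\|F_{jQ}\|_q^2\Big)^{1/2}\lesssim(h\theta)^{-s/2}h^{-ds/2}\Big(\sum_{j,\ \eta_\nu\in Q}|a_{j\nu}|^2\Big)^{1/2}.$$
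The sum of $(h\theta)^{-s/2}$ over dyadic $\theta\gtrsim h^{1/3}$ is $O(h^{-2s/3})$. By (2.1) and (6.3), the low modes contribute $O(h^{-\delta})$.

Together with Section 5, this proves (4.4). Proposition 4 follows, and with it Proposition 5 and Theorem 1. ∎
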